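\documentclass{amsart}
\usepackage{amssymb,amsmath,enumerate}

\theoremstyle{plain}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Corollary}[equation]{Corollary}
\newtheorem{Proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{Paragraph}[equation]{}
\theoremstyle{remark}
\newtheorem{Remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\renewcommand{\H}{\mathrm H}
\renewcommand{\O}{\mathrm O}
\renewcommand{\k}{\kappa}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\nL}{{}_n\mathrm L}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\br}{\operatorname{br}}
\newcommand{\cor}{\operatorname{cor}}
\newcommand{\Gal}{\operatorname{Gal}}

\begin{document}

\title[Cyclic Length in the Wild Brauer Group]
{Cyclic Length in the Wild Brauer Group of the Function Field of a $p$-Adic Curve}
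\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be the function field of a curve over a $p$-adic field $K$.
Brussel, McKinnie, and Tengan proved that ${}_n\Br(F)$ has $\Z/n$-length two when $n$ is prime to $p$.
We prove this whenever $K(\mu_n)/K$ is tamely ramified, in particular for $n=p$ and whenever $\mu_n\subset K$.
We also show that the statement for all $n$ is false for every $F$:
if $n$ is divisible by a large power of $p$, then ${}_n\Br(F)$ is not generated by $\Z/n$-cyclic classes.
For $F=\Q_p(t)$ this happens as soon as $p^3$ divides $n$.
\end{abstract}

\maketitle

\section*{Introduction}

Let $F$ be a field and $n$ a positive integer that is invertible in $F$.
A class in ${}_n\Br(F)=\H^2(F,\mu_n)$ is \emph{$\Z/n$-cyclic} if it is a cup product $(a)\cdot\chi$,
with $a\in F^*$ and $\chi\in\H^1(F,\Z/n)$.
These classes generate ${}_n\Br(F)$ if $\mu_n\subset F$, by the theorem of Merkurjev and Suslin \cite{MS83}.
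The question whether they always do is traced to Albert \cite{Al36}, and is listed as open in \cite[Section 3]{ABGV}.
When they do, the \emph{$\Z/n$-length} $\nL(F)$ is the least $N\le\infty$ such that $N$ of them suffice to express any class.

Now let $F$ be the function field of a curve over a finite extension $K$ of $\Q_p$.
For $n$ prime to $p$, Saltman \cite{Sa97} proved that every class in ${}_n\Br(F)$ has index dividing $n^2$.
The sharper statement $\nL(F)=2$ is due to Suresh \cite{Sur10} for prime $n\ne p$ with $\mu_n\subset F$,
to Brussel and Tengan \cite{BT} for all primes $n\ne p$,
and to Brussel, McKinnie, and Tengan \cite{BMT} for all $n>1$ prime to $p$.
Less is known when $p$ divides $n$.
Parimala and Suresh \cite{PS14} extended the index bound to all $n$.
This settles the length for $n=2$, by Albert's theorem on biquaternion algebras, but does not produce cyclic decompositions in general.
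They also showed in \cite{PS15} that finitely many classes of period $p$ have a common splitting field of degree at most $p^4[K(\mu_p):K]$.
Tengan \cite{Te18} proved cyclicity results for unramified $p$-primary classes on Tate curves.

Our first main result, Theorem~\ref{lengthtwo}, is that $\nL(F)=2$ for every $n>1$ such that $K(\mu_n)/K$ is tamely ramified.
This covers every $n$ not divisible by $p^2$, with no hypothesis on $K$, and every $n$ such that $\mu_n\subset K$.
For these $n$, division algebras of period $n$ and index $n^2$ are therefore decomposable.
If $p$ is odd and $n$ is such a power of $p$, we prove more: any finite set of classes can be written in the form
$(f)\cdot\chi+(g)\cdot\psi$ with the same $f$ and $g$.
For odd $p$ this lowers the bound of \cite{PS15} to $p^2$.

In view of \cite{PS14} one might expect $\nL(F)=2$ for all $n$.
Our second main result, Theorem~\ref{notgenerated}, disproves this.
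If the curve has a closed point whose residue field $K_0$ is such that $p^2$ divides the ramification index of $K_0(\mu_n)/K_0$,
then ${}_n\Br(F)$ is not generated by $\Z/n$-cyclic classes at all.
This answers the question of the first paragraph in the negative.
It also shows that finite $n$-Brauer dimension does not imply generation by $\Z/n$-cyclic classes, which was left open in the introduction of \cite{BMT}.
For $F=\Q_p(t)$ the length is two if $p^2\nmid n$, and generation fails if $p^3\mid n$.
We do not decide the case in between.
For curves with a $K$-point, only ramification indices exactly divisible by $p$ remain undecided.

The proof of the first result uses Kato's filtration \cite{Ka82} and the patching of Harbater, Hartmann, and Krashen \cite{HHK09,HHK15},
a combination introduced in \cite{PS14}.
The choice of $f$ and $g$ on a bipartite model follows \cite{Sa97} and \cite{BMT}.
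What allows us to patch decompositions, rather than splitting fields, is a weak approximation theorem for the relations
$(f)\cdot\chi+(g)\cdot\psi=0$ (Proposition~\ref{relations}).
The second result is proved in Section~\ref{failure}, which depends only on Section~\ref{background}.

\section{Background and Conventions}\label{background}

\begin{Paragraph}{\bf General Conventions.}
All fields other than residue fields have characteristic zero.
We regard $\H^1(E,\Z/m)$ as the $m$-torsion of $\H^1(E,\Q/\Z)$, so that $(a)\cdot\chi\in\Br(E)$ is bilinear and independent of $m$.
Fix compatible primitive roots of unity $\zeta_m$.
If $\mu_m\subset E$, let $\chi_m(b)$ be the Kummer character of $b\in E^*$, and put $\{a,b\}_m=(a)\cdot\chi_m(b)$.
By \cite{MS83} this symbol identifies $K_2(E)/m$ with ${}_m\Br(E)$.
We omit the subscript when $m=p$, and write $\{V,V'\}$ for the group generated by symbols with entries in $V$ and $V'$.
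If $\mu_p\subset E$, $m>1$ is a power of $p$, and $b\in E(\mu_m)^*$, then
\begin{equation}\label{normlift}
(m/p)\cor_{E(\mu_m)|E}\,\chi_m(b)=\chi_p(N_{E(\mu_m)|E}\,b).
\end{equation}

We use Saltman's Grunwald--Wang theorem \cite[Theorem 5.10]{Sa82}.
It says that if $E(\mu_{2^s})/E$ is cyclic, where $2^s$ is the $2$-part of $n$, then $\H^1(E,\Z/n)$ maps onto the product of the groups
$\H^1(E_v,\Z/n)$, for any finite set of inequivalent discrete valuations $v$.
\end{Paragraph}

\begin{Paragraph}{\bf Fixed Slots.}\label{slots}
For $f,g\in E^*$ let $\Phi_n(E;f,g)$ and $Z_n(E;f,g)$ be the image and the kernel of
\[
\H^1(E,\Z/n)^2\longrightarrow{}_n\Br(E),\qquad(\chi,\psi)\longmapsto(f)\cdot\chi+(g)\cdot\psi.
\]
The image depends only on the subgroup of $E^*/n$ generated by $f$ and $g$.
If $E_1/E$ has degree prime to $n$, and $\alpha\in{}_n\Br(E)$ restricts to an element of $\Phi_n(E_1;f,g)$,
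then $\alpha\in\Phi_n(E;f,g)$ by the projection formula.

Let $L$ be a complete discretely valued field whose residue field $\k$ has characteristic $p$ and satisfies $[\k:\k^p]=p$.
For $n$ a power of $p$, we call $(f,g)$ a \emph{frame} for $L$ if $f$ and $g$ generate the same subgroup of $L^*/n$ as a uniformizer $\pi$
and a unit $h$ with $\bar h\notin\k^p$.
A frame remains one over an extension of degree prime to $p$.
\end{Paragraph}

\begin{Paragraph}{\bf An Invariant of Symbols.}\label{nu}
Let $w$ be a valuation on $E$ with value group $\Gamma\simeq\Z^2$, and suppose $\mu_m\subset E$.
Since $w(a)\wedge w(1-a)=0$, there is a homomorphism
\[
\nu:{}_m\Br(E)\longrightarrow(\textstyle\bigwedge^2\Gamma)/m,\qquad\{a,b\}_m\longmapsto w(a)\wedge w(b).
\]
\end{Paragraph}

\begin{Lemma}\label{eigen}
Suppose $w$ is henselian, $\mu_p\subset E$, and $m$ is a power of $p$ such that $E'=E(\mu_m)$ is different from $E$ but has the same value group.
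\begin{enumerate}[\rm a)]
\item If $\chi\in\H^1(E,\Z/m)$ and $(m/p)\chi=\chi_p(b)$, then $w(b)\in p\Gamma$.
\item If $\alpha\in{}_m\Br(E)$, then $\nu((m/p)\alpha)=0$ in $(\bigwedge^2\Gamma)/p$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Choose $\sigma\ne1$ in $\Gal(E'/E)$, and write $\sigma\zeta_m=\zeta_m^c$.
Then $\sigma\chi_m(b')=c^{-1}\chi_m(\sigma b')$, and $\sigma$ preserves $w$.
Write $\chi_{E'}=\chi_m(b')$.
Since $\chi_{E'}$ and $\alpha_{E'}$ are fixed by $\sigma$, the elements $w(b')\in\Gamma/m$ and $\nu(\alpha_{E'})\in(\bigwedge^2\Gamma)/m$ are killed by $c-1$.
These $\Z/m$-modules are free and $c\not\equiv1\pmod m$, so both elements vanish modulo $p$.
Their reductions are $w(b)$ and $\nu((m/p)\alpha)$.
\end{proof}

\begin{Paragraph}{\bf Kato's Filtration.}\label{kato}
Let $L,\k,\pi,h$ be as in \eqref{slots}, with $\mu_p\subset L$.
Put $U^i=1+\pi^i\O_L$, $\br^i=\{U^i,L^*\}$, $\lambda=\zeta_p-1$, and $e'=p\,v_L(\lambda)$.
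On $\k$ put $\partial=\bar h\,d/d\bar h$ and $\wp(c)=c^p-c$.
The elements of $U^{e'+1}$, and the elements $1+\lambda^p(c^p-c)$ with $c\in\O_L$, are $p$-th powers.
If $p\mid i$ and $0<i<e'$, then $1+\pi^ic^p\in L^{*p}U^{i+1}$.
As $\Omega^1_\k=\k\,d\log\bar h$ and $\Omega^2_\k=0$, Kato's theorem \cite[Theorem 2]{Ka82} (see also \cite[Section 5]{BK86}) gives the following.
\begin{enumerate}[\rm(K1)]
\item If $b$ is a unit and $\{b,\pi\}\in\br^1$, then $\bar b\in\k^p$.
\item If $0<i<e'$ and $p\nmid i$, then $\bar a\mapsto\{1+\pi^ia,h\}$ is an isomorphism $\k\to\br^i/\br^{i+1}$.
\item If $0<i<e'$ and $p\mid i$, then $\{U^i,h\}\subset\br^{i+1}$, and $\bar b\mapsto\{1+\pi^ib,\pi\}$ is an isomorphism $\k/\k^p\to\br^i/\br^{i+1}$.
\item The map $(\bar a,\bar b)\mapsto\{1+\lambda^pa,h\}+\{1+\lambda^pb,\pi\}$ is an isomorphism from $\k/(\wp\k+\partial\k)\oplus\k/\wp\k$ to $\br^{e'}$.
\end{enumerate}
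\end{Paragraph}

\begin{Paragraph}{\bf Basic Setup.}\label{setup}
From now on $K$ is a finite extension of $\Q_p$, and $F$ is the function field of a smooth projective geometrically connected curve $X_K$.
We let $X/\O_K$ be a regular projective model whose reduced closed fiber $C=\bigcup C_i$ has strict normal crossings.
Let $F_{C_i}$ be the completion of $F$ at $C_i$.
For a closed point $P$, let $F_P$ be the fraction field of $\widehat\O_{X,P}$.
Each branch $\mathfrak b$ of $C$ at $P$ defines a discrete valuation on $F_P$.
The completion $F_{\mathfrak b}$ has residue field $\k(P)((t))$, and a frame for $F_{C_i}$ is a frame for $F_{\mathfrak b}$ at every branch on $C_i$.

Let $\mathcal P$ be a finite set of closed points that meets every $C_i$ and contains the singular points of $C$.
To $U_i=C_i\setminus\mathcal P$ is attached a field $F_{U_i}$ as in \cite{HHK09}.
It is contained in $F_{C_i}$, in $F_P$ for $P\in U_i$, and in $F_{\mathfrak b}$ for the branches on $C_i$.
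We call the $F_{U_i}$, and the $F_P$ with $P\in\mathcal P$, the \emph{patches}. We need three facts.
\begin{enumerate}[\rm(P1)]
\item Let $G=\Z/n$ or $\mu_n$. Classes in $\H^1(-,G)$ over the patches that agree over $F_{\mathfrak b}$, for all branches at points of $\mathcal P$,
come from a class in $\H^1(F,G)$ \cite[Theorems 2.4 and 3.5]{HHK15}.
\item A class in $\Br(F)$ that vanishes over every patch is zero \cite[Theorem 5.1]{HHK09}.
\item A class in $\Br(F)$ that vanishes over every $F_{C_i}$ vanishes over every $F_{U_i}$ if $\mathcal P$ is large enough \cite[Proposition 5.8]{HHK15}.
\end{enumerate}

\emph{In Sections \ref{local}--\ref{choosing}, $n>1$ is a power of $p$ and $K(\mu_n)/K$ is tamely ramified.}
Then $K(\mu_n)/K(\mu_p)$ has $p$-power degree, so it is unramified and cyclic.
In particular Saltman's theorem applies to $F$.
\end{Paragraph}

\section{Local Theory}\label{local}

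\begin{Paragraph}{\bf Local Setup.}\label{localsetup}
Let $A$ be a complete regular local $\O_K$-algebra with fraction field $E$ of characteristic zero.
Let $x$ be a regular parameter that divides $p$, and put $\bar A=A/x$.
We consider three cases, each with an element $h\in A$ and a ring $R$ in which $p$ is assumed invertible.
\begin{enumerate}[\rm(I)]
\item $\bar A=\k$ is a global or local field, $\bar h\notin\k^p$, and $R=E$.
\item $A$ has dimension two and finite residue field, $h\in A^*$, $d\bar h$ vanishes to order at most one, and $R=A[1/x]$.
\item $A$ has dimension two, finite residue field, and maximal ideal $(x,h)$, and $R=A[1/xh]$.
\end{enumerate}
Call $y\in A$ a \emph{$p$-basis} if $1,\bar y,\dots,\bar y^{p-1}$ is a basis of $\bar A$ over $\bar A^p$, or equivalently if $d\bar y$ generates $\Omega^1_{\bar A}$.
Fix a $p$-basis $y$, taking $y\in A^*$ in cases (I) and (II) and $y=h$ in case (III), and put $\partial=\bar y\,d/d\bar y$.

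Suppose $\mu_p\subset A$, and for $\delta\in R^*\cap xA$ put $W(\delta)=\{1+\delta A,R^*\}$.
This group is zero if $p^3$ divides $\delta$.
For $u\in R^*$, the class of $\{1+\delta a,u\}$ modulo $W(\delta x)$ is additive in $a$ and depends only on $\bar a$.
We denote it by $\{1+\delta\bar a,u\}$.
\end{Paragraph}

The next lemma is a form of the symbol calculus of \cite[Section 4]{BK86}; compare \cite[Proposition 2.2]{PS14}.

\begin{Lemma}\label{calculus}
Assume \eqref{localsetup} and $\mu_p\subset A$. Let $a\in A$ and $u\in A^*$.
\begin{enumerate}[\rm a)]
\item $\{1+\delta\bar a,u\}=\{1+\delta\bar a\,\partial\bar u/\bar u,\,y\}$.
\item $\{1+\delta\,\partial\bar a,y\}=-\{1+\delta\bar a,\delta\}$.
\item If $v\in A^*$ is a $p$-basis then $\{v,A^*\}=\{v,1+xA\}$. Moreover $\{A^*,A^*\}=\{1+xA,A^*\}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The units of a local ring generate it additively.
So we may assume $a\in A^*$, and we may write $\bar u=\sum_l\bar c_l^{\,p}\bar y^{j_l}$ with $c_l\in A^*$.
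Put $b=a/u$. Applying $\{1+z,-z\}=0$ twice, we find modulo $W(\delta x)$ that
\begin{align*}
\{1+\delta a,u\}&=-\{1+\delta bu,-\delta b\}\\
&\equiv-\sum_l\{1+\delta bc_l^py^{j_l},-\delta b\}=\sum_l j_l\{1+\delta bc_l^py^{j_l},y\}.
\end{align*}
This proves (a).
For (b), use $\{1+\delta a,a\}=-\{1+\delta a,-\delta\}$, and apply (a) with $u=a$ and with $u=-1$.

For (c), write $\bar u=\sum_{j<p}\bar c_j^{\,p}\bar v^j$.
The norm of $\sum c_jT^j$ from $A[T]/(T^p-v)$ is congruent to $u$ modulo $x$, and its symbol with $v$ vanishes.
This gives the first claim.
The second follows because the units that are $p$-bases generate $A^*$: if $v$ is one, then so is $u$ or $uv$.
\end{proof}

\begin{Proposition}\label{modp}
Assume \eqref{localsetup} and $\mu_p\subset A$. Every $\beta\in{}_p\Br(R)$ has the form
\[
\beta=k\{h,x\}+\{h,a\}+\{x,b\},\qquad k\in\Z,\quad a,b\in A^*.
\]
In cases {\rm(I)} and {\rm(II)} we may take $k=0$ and $a\in1+xA$.
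\end{Proposition}

\begin{proof}
We first show that $\beta\in\{R^*,R^*\}$. In case (I) this is \cite{MS83}.
In the other cases $R$ is a Dedekind domain.
The group $K_2(A)$ of the local ring $A$ is generated by symbols \cite[III.5.10.5]{We13}.
Consider the localization sequences \cite[V.6]{We13} for $A\to A[1/x]$ and, in case (III), for $A[1/x]\to R$.
The quotients $A/x$ and $A[1/x]/h$ are local, and their units lift.
It follows that $K_1(R)=R^*$ and that $K_2(R)$ is generated by symbols of units.
In particular the sequence
\[
K_2(R)\longrightarrow K_2(E)\longrightarrow\bigoplus_{\mathfrak q\ne0}(R/\mathfrak q)^*\longrightarrow0
\]
is exact. Represent $\beta$ by an element of $K_2(E)$.
Its tame symbols are $p$-th powers, since $\beta$ is unramified on $R$.
After changing it by an element of $pK_2(E)$ it therefore comes from $K_2(R)$, as required.
Since $\{z,z\}=\{z,-1\}$, it remains to treat $\{A^*,A^*\}$, which lies in $W(x)$ by Lemma~\ref{calculus}(c).

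In cases (I) and (II) we have $\bar A=(\partial\bar h/\bar h)\bar A+\partial\bar A$.
Indeed, either $\partial\bar h$ is a unit, or it generates the maximal ideal, and then the elements $\partial(c\bar y)=c\bar y$, with $c$ constant, represent all residue classes.
Lemma~\ref{calculus}(a,b) now gives
\[
W(x^i)\subset\{1+x^iA,h\}+\{1+x^iA,x\}+W(x^{i+1}).
\]
As $W(x^i)=0$ for large $i$, these cases are done.

In case (III) put $\Sigma=\{x,R^*\}+\{y,R^*\}$.
By Lemma~\ref{calculus}(a), $W(\delta)\subset\Sigma+W(\delta x)$ whenever $x\mid\delta$.
If $y\nmid p$, this gives $W(x)\subset\Sigma$.
Suppose $y\mid p$. Then the lemma also applies with $x$ and $y$ interchanged, and we get $W(xy)\subset\Sigma$.
It suffices to show $\{1+xA,A^*\}\subset W(xy)$.
The group $1+xA$ is generated by the elements $1-s$ with $s\in xA^*$, and these are $p$-bases modulo $y$.
By Lemma~\ref{calculus}(c) we need only consider $\{1-s,1-s'\}$ with $s'\in yA$.
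The Steinberg relation for $(1-ss')/(1-s)$ gives
\[
\{1-s,1-s'\}=\{1-ss',\,-s(1-s')/(1-s)\}\in W(xy).\qedhere
\]
\end{proof}

\begin{Proposition}\label{modn}
Assume \eqref{localsetup}, with $\k$ global in case {\rm(I)}. Then ${}_n\Br(R)\subset\Phi_n(E;h,x)$.
\end{Proposition}

\begin{proof}
Write $-p$ as a unit $u$ times a power of $x$, or times a monomial in $x$ and $h$ in case (III).
Adjoin $(p-1)$-st roots of $u$ and $x$, and also of $h$ in case (III).
The result is a ring of the same type, of degree prime to $p$ over $A$.
It contains a $(p-1)$-st root of $-p$, hence contains $\mu_p$.
By \eqref{slots} we may therefore assume $\mu_p\subset A$.

We prove ${}_m\Br(R)\subset\Phi_m(E;h,x)$ by induction on the divisor $m$ of $n$.
Let $A'$ be the integral closure of $A$ in $E(\mu_m)$.
It is \'etale over $A$, being obtained from an unramified extension of $K(\mu_p)$. Put $R'=R\otimes_AA'$.
Let $\alpha\in{}_m\Br(R)$ and $\beta=(m/p)\alpha$.
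It suffices to write $\beta=\{h,a\}+\{x,b\}$ with $a$ and $b$ norms of units of $R'$.
For then \eqref{normlift} supplies $\chi,\psi\in\H^1(R,\Z/m)$ such that $\alpha-(h)\cdot\chi-(x)\cdot\psi$ lies in ${}_{m/p}\Br(R)$.

Write $\beta$ as in Proposition~\ref{modp}. If $A'=A$ we are done, so assume $A'\ne A$.
In cases (II) and (III) every unit of $A$ is a norm from $A'$.
In case (III) we also have $p\mid k$.
To see this, apply Lemma~\ref{eigen}(b) to the henselization of $E$ at the composite of the $x$-adic and $\bar h$-adic valuations.

In case (I) the elements of $1+xA$ are norms.
So it suffices to show that $\bar b$ is a $p$-th power times a norm from the residue field $\k'$ of $A'$.
Let $\omega$ be a character defining the constant extension $\k'/\k$, and let $d_P$ be its local degree at a place $P$.
If $d_P>1$, apply Lemma~\ref{eigen}(b) to the henselization at the composite $w$ of the $x$-adic and $P$-adic valuations.
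Since $w(a)=0$, we get $p\mid v_P(\bar b)$.
Hence every local invariant of $(\bar b)\cdot\omega$ has the form $p\gamma_P$, with $\gamma_P\in d_P^{-1}\Z/\Z$ and almost all $\gamma_P$ zero.
The sum of the $\gamma_P$ is killed by $p$, so we can make it zero by changing one $\gamma_P$ for which $d_P>1$.
By class field theory the $\gamma_P$ are then the invariants of a class $(c)\cdot\omega$, and $\bar b/c^p$ is a norm from $\k'$.
\end{proof}

\section{Gluing Theory}\label{gluing}

Two decompositions of a class with the same slots $f,g$ differ by an element of $Z_n$.
To glue decompositions we must extend such elements from the branches to the patches.

\begin{Proposition}\label{relations}
Let $E\supset K$ be a field, and let $L_1,\dots,L_s$ be its completions at inequivalent discrete valuations whose residue fields are local fields of characteristic $p$.
Suppose $f,g\in E^*$ form a frame for each $L_j$. Then the map
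\[
Z_n(E;f,g)\longrightarrow\prod_jZ_n(L_j;f,g)
\]
is surjective.
\end{Proposition}

\begin{proof}
By restriction and corestriction for $E(\mu_p)/E$ we may assume $\mu_p\subset K$.
Let $L$ be one of the $L_j$, let $m\mid n$, and put $L'=L(\mu_m)$.
If $i,l\in\Z$ and $\theta\in L'^*$ is a norm from the \'etale algebra $L'[T]/(T^m-f^lg^i)$, then $\{f^lg^i,\theta\}_m=0$. Hence
\[
(l\chi,i\chi)\in Z_m(L;f,g),\qquad\text{where }\chi=\cor_{L'|L}\chi_m(\theta).
\]
Call such elements \emph{elementary}.
Each of them comes from an element of $Z_n(E;f,g)$ that vanishes over the other $L_j$.
Indeed, use weak approximation in $E(\mu_m)[T]/(T^m-f^lg^i)$ to approximate the given element over one completion of $E(\mu_m)$,
and to approximate $1$ over the other completions lying above the $L_j$. Then take the norm and corestrict.

It remains to show that the elementary elements generate $Z_n(L;f,g)$.
This statement is unchanged if $f$ and $g$ are multiplied by $n$-th powers or transformed by $\mathrm{GL}_2(\Z/n)$.
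So we may take $(f,g)=(h,\pi)$ and use the notation of \eqref{kato}.
We argue by induction on $m$.
Given $z\in Z_m(L;h,\pi)$, write $(m/p)z=(\chi_p(a),\chi_p(b))$, so that
\begin{equation}\label{relation}
\{h,a\}+\{\pi,b\}=0.
\end{equation}
Put $N=N_{L'|L}$, and call $(N\theta^l,N\theta^i)$ an \emph{elementary pair} if $\theta$ is as above.
By \eqref{normlift} it suffices to reduce $(a,b)$ to $(1,1)$ using elementary pairs and $p$-th powers, since the remainder of $z$ then lies in $Z_{m/p}$.
These operations preserve \eqref{relation}.
The extension $L'/L$ is unramified, and its residue field $\k'$ is a constant extension of $\k$ with basis $1,\bar h,\dots,\bar h^{m-1}$ over $\k'^m$.

\emph{Step 1: reduction to $a,b\in U^1$.}
If $L'=L$, the elementary pairs $(-h\pi,-h\pi)$ and $(1,-\pi)$ make $a$ and $b$ units.
If $L'\ne L$, Lemma~\ref{eigen}(a) lets us assume that $a$ and $b$ are units for the rank two valuation of $L$.
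In both cases $\bar a$ is the norm of some $\sum_{l<m}\bar c_l^{\,m}\bar h^l\in\k'$.
This element is the residue of the norm $\theta$ of $\sum c_lT^l$ from $L'[T]/(T^m-h)$.
Dividing by $(N\theta,1)$, we get $a\in U^1$.
Then $\bar b\in\k^p$ by (K1), so we may assume $b\in U^1$.

\emph{Step 2: from $U^i$ to $U^{i+1}$, for $1\le i\le e'$.}
Write $a=1+\pi^ia_0$ and $b=1+\pi^ib_0$.
For $c\in\O_{L'}$, the element $1-c^mh^l\pi^i$ is the norm of $1-cT$ from $L'[T]/(T^m-h^l\pi^i)$.
The trace $\k'\to\k$ is surjective and commutes with $m$-th powers.
So for every $c\in\O_L$ and $0\le l<m$ there is an elementary pair
\[
(\vartheta^l,\vartheta^i),\qquad\vartheta\equiv1+c^mh^l\pi^i\pmod{\pi^{i+1}}.
\]
If $p\nmid i$, these pairs make $\bar b_0=0$, and then $\bar a_0=0$ by (K2).

If $p\mid i$, then $\vartheta^i$ is a $p$-th power.
So without changing $b$ we may alter $\bar a_0$ by any element of $\bigoplus_{p\nmid l}\k^m\bar h^l=\partial\k$.
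If $i<e'$, we use this to make $\bar a_0\in\k^p$, while $\bar b_0\in\k^p$ by (K3). Thus $a,b\in L^{*p}U^{i+1}$.
Finally let $i=e'$. Note that $\lambda^p/\pi^{e'}$ is the $p$-th power of a unit.
By (K4), $b$ is a $p$-th power, and after changing $a$ by a $p$-th power we have $\bar a_0\in\partial\k$.
So we can make $\bar a_0=0$.
Since $U^{e'+1}\subset L^{*p}$, the proof is complete.
\end{proof}

\begin{Theorem}\label{localglobal}
Assume \eqref{setup}, and let $f,g\in F^*$ form a frame for every $F_{C_i}$.
If $\alpha\in{}_n\Br(F)$ lies in $\Phi_n(F_P;f,g)$ for every closed point $P$ of $X$, then $\alpha\in\Phi_n(F;f,g)$.
\end{Theorem}

\begin{proof}
By case (I) of Proposition~\ref{modn}, $\alpha\in\Phi_n(F_{C_i};f,g)$ for all $i$.
By Saltman's theorem the characters involved come from $F$.
Subtracting an element of $\Phi_n(F;f,g)$, we may assume that $\alpha$ vanishes over each $F_{C_i}$.
Choose $\mathcal P$ as in (P3).

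For $P\in\mathcal P$ write $\alpha=(f)\cdot\chi_P+(g)\cdot\psi_P$ over $F_P$.
At each branch $\mathfrak b$ at $P$, the pair $(\chi_P,\psi_P)$ lies in $Z_n(F_{\mathfrak b};f,g)$.
By Proposition~\ref{relations} we may change it by an element of $Z_n(F_P;f,g)$ so that it vanishes at all these branches.
By (P1) there are then $\chi,\psi\in\H^1(F,\Z/n)$ that restrict to $\chi_P,\psi_P$ over each $F_P$ with $P\in\mathcal P$, and to zero over each $F_{U_i}$.
By (P2), $\alpha=(f)\cdot\chi+(g)\cdot\psi$.
\end{proof}

In characteristic two the zeros of an exact differential are never simple, so case (II) does not cover critical points.
At these points we will change one slot.

\begin{Proposition}\label{change}
Assume \eqref{setup}. Let $P$ be a regular point of $C$, let $A=\widehat\O_{X,P}$, and suppose $\mu_n\subset A$.
Let $g$ be a local equation for $C$, and let $L$ be the field of the branch at $P$, with residue field $\k$.
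Let $\alpha\in{}_n\Br(A[1/g])$, and let $h\in\O_L$ satisfy $\bar h\notin\k^p$.
Then there is an $h_P\in F_P^*$ such that $h_P/h\in L^{*n}$ and $\alpha\in\Phi_n(F_P;h_P,g)$.
\end{Proposition}

\begin{proof}
Let $(g,t)$ be the maximal ideal of $A$.
The forms $d\log\bar t$ and $d\log(1+\bar t)$ are linearly independent over $\k^p$.
So we can choose $h_0\in\{t,1+t\}$ such that $d\log\bar h_0$ and $d\log\bar h$ are independent over $\k^p$.
By Proposition~\ref{modn}, $\alpha\in\Phi_n(F_P;h_0,g)$.

Put $M={}_n\Br(L)/\{g,L^*\}_n$. We claim that the map
\[
U^1\longrightarrow M\times M,\qquad u\longmapsto(\{h_0,u\}_n,\{h,u\}_n)
\]
is surjective. It suffices to check this modulo $p$, and $M/p={}_p\Br(L)/\{g,L^*\}$ by \cite{MS83}.
Apply Lemma~\ref{calculus} to $\O_L$ with $x=g$.
It shows that $M/p$ is exhausted by the images of the groups $W(g^i)$, $i\ge1$, and that each graded piece is a quotient of $\k/\partial\k$.
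On the $i$-th piece our map is, up to sign,
\[
\k\longrightarrow(\k/\partial\k)^2,\qquad\bar a\longmapsto(\bar a\,\partial\bar h_0/\bar h_0,\ \bar a\,\partial\bar h/\bar h).
\]
Since $\k/\partial\k$ has dimension one over $\k^p$, multiplication $\k\times\k\to\k/\partial\k$ is a perfect $\k^p$-bilinear pairing.
The claim follows from the choice of $h_0$.

By the claim there is a $\theta\in(1+t)U^1$ such that $\{h_0,\theta\}_n=\{h,\theta\}_n=\alpha$ in $M$.
Apply Proposition~\ref{relations} to the frame $(h_0,g)$.
After changing $\theta$ by an element of $L^{*n}$, we may assume that $\theta\in F_P^*$ and that $\alpha-\{h_0,\theta\}_n\in\{g,F_P^*\}_n$ over $F_P$.
Now $(\theta,g)$ is also a frame for $L$, and $\{\theta,h/h_0\}_n\in\{g,L^*\}_n$.
A second application of Proposition~\ref{relations} gives $c\in F_P^*\cap(h/h_0)L^{*n}$ with $\{\theta,c\}_n\in\{g,F_P^*\}_n$.
Take $h_P=h_0c$.
\end{proof}

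\section{Choosing the Slots}\label{choosing}

We first work on one component of $C$.
The device of adding $p$-th powers to control derivatives separately is borrowed from Poonen \cite{Po04}.

\begin{Lemma}\label{curve}
Let $Y$ be a smooth projective geometrically connected curve over a finite field of characteristic $p$, with function field $\k$.
Let $Q$ be a closed point of degree prime to $p$, and $S$ a finite set of other closed points.
Let $h_0\in\k^*$, let $N_0$ be an integer, and if $p=2$ let $d$ be a power of $2$.
Then there is an $h\in\k^*$ such that:
\begin{enumerate}[\rm a)]
\item $h/h_0$ has value $1$ at each point of $S$;
\item $h$ has a pole at $Q$ whose order is at least $N_0$ and is prime to $p$;
\item outside $S\cup\{Q\}$, $h$ is regular and its zeros are simple;
\item outside $S\cup\{Q\}$, the zeros of $dh$ are simple if $p$ is odd, and lie at points of degree divisible by $d$ if $p=2$.
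\end{enumerate}
\end{Lemma}

\begin{proof}
Let $\mathcal O$ be the coordinate ring of $Y\setminus\{Q\}$.
Choose $t\in\mathcal O$ with a pole of order prime to $p$ at $Q$, and write $'$ for $d/dt$.
Let $T\subset Y\setminus\{Q\}$ be a finite set that properly contains $S$ and contains the zeros of $dt$ in $Y\setminus\{Q\}$.
Choose $h_1$ that satisfies (a), is regular outside $S\cup\{Q\}$, and has simple zeros at $T\setminus S$. Then $h_1'\ne0$.
The class group of $\mathcal O$ is finite, so there is a $\phi\in\mathcal O$ that vanishes exactly on $T$.
We take it to vanish to such high order that adding elements of $\phi\mathcal O$ preserves the conditions on $h_1$.
Adding $\phi^pt^2$ and then $\phi^p$ to $h_1$ if necessary, we may assume that $h_1''\ne0$ if $p$ is odd, and that $h_1-th_1'\ne0$.
For $b\in\mathcal O$ put $h=h_1+(\phi b)^pt$. Then
\[
h'=h_1'+(\phi b)^p,\qquad h''=h_1'',\qquad h-th'=h_1-th_1'.
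\]
Condition (a) holds, (c) and (d) hold at $T\setminus S$, and (b) holds if $b$ has a pole of large order at $Q$.

Outside $T\cup\{Q\}$, a multiple zero of $h$ is a common zero of $h'$ and $h_1-th_1'$, and a multiple zero of $dh$ is a common zero of $h'$ and $h_1''$.
If $p$ is odd, choose $b$ with a large pole such that $h'$ is nonzero at the finitely many zeros of $h_1''(h_1-th_1')$ outside $T\cup\{Q\}$.

If $p=2$, then $h_1'=s^2$ for some $s\in\k^*$, and $h'=(s+\phi b)^2$.
Replacing $\phi$ by a power, we may assume that $\mathfrak m=\sum_{P\in T}v_P(\phi/s)P$ has positive coefficients.
Let $D$ be the part of $\div(s)$ outside $T$.
As $\deg Q$ is odd, there are arbitrarily large $N$ such that $d$ divides $\deg(NQ+D)$.
Every ray class modulo $\mathfrak m$ of large enough degree contains a closed point, by Chebotarev's theorem \cite[Chapter 9]{Ro02}.
So for large such $N$ there is a $u\equiv1\pmod{\mathfrak m}$ with $\div(u)=P_0-NQ-D$, where $P_0$ is a closed point.
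Take $b=s(u-1)/\phi\in\mathcal O$.
The only zero of $h'=(su)^2$ outside $T\cup\{Q\}$ is $P_0$.
Its degree is divisible by $d$, and is too large for it to be a zero of $h_1-th_1'$.
\end{proof}

When $p=2$ we will always take $d=[K(\mu_n):K]$, and measure degrees on $C_i$ over its field of constants.

\begin{Lemma}\label{lift}
Assume \eqref{setup}. Let $B\supset C$ be a reduced divisor with strict normal crossings, and $G$ a divisor supported on $B$.
Let $\tau_i\in F^*$ be such that $C_i$ is not a component of $\div(\tau_i)-G$.
Let $S$ be a finite set of closed points that meets each $C_i$, contains the singular points of $B$, and contains the intersection of $C_i$ with the support of $\div(\tau_i)-G$ for each $i$.
Then there is an $f\in F^*$ with
\[
\div(f)=G+H-\sum_iN_iD_i,\qquad p\nmid N_i,
\]
such that:
\begin{enumerate}[\rm a)]
\item $H+\sum D_i$ is a reduced horizontal divisor that avoids $S$, and its components are disjoint, regular, and transverse to $C$;
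\item $D_i$ meets $C$ in a point $Q_i\in C_i$, and $h_i=(f/\tau_i)|_{C_i}$ satisfies Lemma~{\rm\ref{curve}(b,c,d)} for $Q_i$ and $S\cap C_i$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Choose $Q_i\in C_i\setminus S$ of degree prime to $p$, and a regular horizontal prime divisor $D_i$ transverse to $C$ at $Q_i$.
The divisor $\sum D_i$ has positive degree on each $C_i$, so it is ample.
Put $\mathcal L=\O_X(\sum N_iD_i-G)$.
By Serre's theorem there is an $N_0$ such that $\H^1(X,\mathcal L(-C))=0$ when all $N_i=N_0$.
Since the $D_i$ are affine, this remains true when all $N_i\ge N_0$.

The semilocal ring of $X$ at $S$ is factorial, so there is an $f_0\in F^*$ whose divisor is $G$ near $S$.
Apply Lemma~\ref{curve} on $C_i$ to $(f_0/\tau_i)|_{C_i}$.
Let $h_i$ be the resulting function, and $N_i$ the order of its pole at $Q_i$.
Then $\tau_ih_i$ is a section of $\mathcal L|_{C_i}$.
It has only simple zeros, does not vanish at $Q_i$, and has the same nonzero value as $f_0$ at each point of $S\cap C_i$.
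These sections therefore glue to a section of $\mathcal L|_C$, which lifts to some $f\in\H^0(X,\mathcal L)$.
The zero divisor $H$ of this section cuts out a reduced divisor on $C$ that avoids $S$ and the $Q_i$. This gives (a).
\end{proof}

\begin{Theorem}\label{twoslots}
Let $n$ be a power of $p$ such that $K(\mu_n)/K$ is tamely ramified.
For every $\alpha\in{}_n\Br(F)$ there are $f,g\in F^*$ and $\chi,\psi\in\H^1(F,\Z/n)$ such that
\[
\alpha=(f)\cdot\chi+(g)\cdot\psi.
\]
If $p$ is odd, the same $f$ and $g$ can be used for any finite set of classes.
\end{Theorem}

\begin{proof}
By resolution of singularities \cite[9.2.26]{Liu} there are a model $X$ and a reduced divisor $B\supset C$ with strict normal crossings,
such that the given classes lie in $\Br(X\setminus B)$.
After blowing up each singular point of $C$ once, the dual graph of $C$ is bipartite.
Apply Lemma~\ref{lift} with $G=B$, call the resulting function $g$, and replace $B$ by the support of $\div(g)$.
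Then $B$ still has strict normal crossings, $g$ is a uniformizer at each $C_i$, and $g$ has order prime to $p$ along every component of $B$.

Each horizontal component of $B$ has a single closed point, so the dual graph of $B$ is also bipartite.
Let $B^+$ be the sum of the components in one of its two classes, and let $\epsilon_i\in\{0,1\}$ be the coefficient of $C_i$ in $B^+$.
Apply Lemma~\ref{lift} with $G=B^+$, $\tau_i=g^{\epsilon_i}$, and $S$ the set of singular points of $B$, to obtain $f$.
Since $h_i$ has a pole of order prime to $p$, the pair $(f,g)$ is a frame for each $F_{C_i}$.

Let $P\in C_i$ be a closed point, and suppose first that $P$ lies in $S$, on $H$, or on $D_i$.
Then there are regular parameters at $P$ such that $B$ is locally contained in the union of their zero loci,
and $f$ and $g$ are units times monomials in them.
The determinant of the exponents is prime to $p$.
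At a point of $S$ this holds because $f$ is a local equation for one of the two components of $B$.
At the other points it holds because $g$ is a local equation for $C$.
Inverting the matrix of exponents modulo $n$, we see that $f$ and $g$ generate the same subgroup of $F_P^*/n$ as unit multiples of the two parameters.
So $\alpha\in\Phi_n(F_P;f,g)$ by case (III) of Proposition~\ref{modn}.

At any other point $P\in C_i$, the function $g$ is a local equation for $B$, and $h=f/g^{\epsilon_i}$ is a unit that restricts to $h_i$.
Case (II) of Proposition~\ref{modn} gives $\alpha\in\Phi_n(F_P;f,g)$, unless $p=2$ and $dh_i$ vanishes at $P$.
For odd $p$ the theorem now follows from Theorem~\ref{localglobal}.

Let $p=2$, and let $\mathcal P_0$ be the finite set of exceptional points.
At each $P\in\mathcal P_0$ we have $\mu_n\subset\widehat\O_{X,P}$, by Lemma~\ref{curve}(d) and because $K(\mu_n)/K$ is unramified of degree $d$.
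Let $h_P$ be given by Proposition~\ref{change}, and take $\mathcal P=S\cup\mathcal P_0$.
By (P1) there is an $f_1\in F^*$ that agrees modulo $n$-th powers with $g^{\epsilon_i}h_P$ over $F_P$ for $P\in\mathcal P_0\cap C_i$,
and with $f$ over all other patches.
Then $(f_1,g)$ is a frame for each $F_{C_i}$, and $\alpha\in\Phi_n(F_P;f_1,g)$ for every closed point $P$.
Theorem~\ref{localglobal} completes the proof.
\end{proof}

\section{$\Z/n$-Length and Decomposability}

\begin{Theorem}\label{lengthtwo}
Let $F$ be the function field of a curve over a $p$-adic field $K$, and let $n>1$ be an integer such that $K(\mu_n)/K$ is tamely ramified.
Then ${}_n\Br(F)$ is generated by $\Z/n$-cyclic classes, and $\nL(F)=2$.
In particular this holds if $p^2\nmid n$ or if $\mu_n\subset K$.
\end{Theorem}

\begin{proof}
Write $n=qn'$, with $q$ a power of $p$ and $p\nmid n'$.
A class in ${}_q\Br(F)$ is a sum of two $\Z/q$-cyclic classes by Theorem~\ref{twoslots}.
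A class in ${}_{n'}\Br(F)$ is a sum of two $\Z/n'$-cyclic classes by \cite[Theorem 5.1]{BMT}.
Choose $j$ with $j\equiv1\pmod q$ and $n'\mid j$. If $q\chi=0$ and $n'\chi'=0$, then
\[
(a)\cdot\chi+(a')\cdot\chi'=(a^ja'^{1-j})\cdot(\chi+\chi').
\]
Hence $\nL(F)\le2$.

For the lower bound we follow \cite{BMT}.
Let $\k=\k(C_1)$, and let $\omega$ be a constant character of $\k$ of order $n$.
Choose a class in ${}_n\Br(\k)$ with invariant $1/n$ at a place that splits completely in $\k(\omega)$.
Since $\k$ is a global function field, this class has the form $(\bar u)\cdot\theta$ with $\theta\in\H^1(\k,\Z/n)$.
By Saltman's theorem the unramified lifts of $\theta$ and $\omega$ to $F_{C_1}$ come from $\H^1(F,\Z/n)$.
Let $u\in F$ lift $\bar u$, and let $\pi\in F$ be a uniformizer at $C_1$.
By the index formula \cite[Theorem 5.15]{JW90}, the class $(u)\cdot\theta+(\pi)\cdot\omega$ has index $n^2$ over $F_{C_1}$.
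So it is not $\Z/n$-cyclic.
\end{proof}

\begin{Corollary}
In the situation of Theorem~\ref{lengthtwo}, every $F$-division algebra of period $n$ and index $n^2$ is a tensor product of two cyclic algebras of degree $n$.
\end{Corollary}

\begin{proof}
It is Brauer equivalent to such a product, and the two algebras have the same degree.
\end{proof}

\begin{Corollary}
If $p$ is odd, every finite subset of ${}_p\Br(F)$ is split by an extension $F(\sqrt[p]f,\sqrt[p]g)$ of degree at most $p^2$.
\end{Corollary}

\begin{proof}
Take $n=p$ in Theorem~\ref{twoslots}.
\end{proof}

\section{Classes That Are Not Sums of $\Z/n$-Cyclic Classes}\label{failure}

We now drop the tameness hypothesis.
The obstruction will be the invariant $\nu$ of \eqref{nu}, at a valuation for which adjoining $\mu_n$ enlarges the value group in two independent directions.

\begin{Proposition}\label{wildfield}
Let $n=p^r$, and let $K_1\supset\mu_p$ be a $p$-adic field such that $K_1(\mu_n)/K_1$ is cyclic and totally ramified of degree $d\ge p^2$.
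Then the valuation of $K_1$ extends to a real valuation $w$ on $K_1(T)$, with $w(T)>0$, that has the following property.
If $E$ is any dense subfield of the completion $L$, then ${}_n\Br(E)$ is not generated by $\Z/n$-cyclic classes.
\end{Proposition}

\begin{proof}
Normalize the valuation $v$ of $K_1$ to have value group $\Z$.
Let $K'=K_1(\mu_n)$, with uniformizer $\pi'$, and let $K_2$ be its subfield of degree $p$ over $K_1$.
Put $\varpi=N_{K'|K_2}\pi'$, and let $\phi$ be the minimal polynomial of $\varpi$ over $K_1$.
Since $K_2/K_1$ is wildly ramified, there is an irrational number $\rho$ such that
\[
1/p=v(\varpi)<\rho<v(\varpi-\tau\varpi)\qquad\text{for all }\tau\ne1\text{ in }\Gal(K_2/K_1).
\]
Define $w$ on $K'(T)$ by $w(\sum a_j(T-\varpi)^j)=\min_j(v(a_j)+j\rho)$.
Then $w(T)=1/p$ and $w(\phi(T))=p\rho$.
A polynomial over $K_1$ is a sum of terms $a_{ij}T^i\phi(T)^j$ with $0\le i<p$, and the nonzero terms have distinct values.
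So the value groups of $L$ and $L'=L(\mu_n)$ are
\[
\Gamma=\tfrac1p\Z+p\rho\Z,\qquad\Gamma'=\tfrac1d\Z+\rho\Z.
\]
The index is $d$, so $G=\Gal(L'/L)$ is cyclic of order $d$.
Because $p^2\mid d$, we have
\begin{equation}\label{normvalues}
w(N_{L'|L}L'^*)=d\,\Gamma'\subset p\Gamma.
\end{equation}

Next we check that $\cor:\H^1(L',\Z/n)\to\H^1(L,\Z/n)$ is surjective.
The argument is the one behind the generic cyclic extensions of \cite{Sa82}.
Let $\sigma$ generate $G$, with $\sigma\zeta_n=\zeta_n^c$ and $c>1$.
The integer $c^{d/p}$ is congruent to $1$ modulo $p$, and modulo $4$ if $p=2$, but not modulo $n$.
Hence $n$ is the exact power of $p$ dividing $c^d-1$.
The $p$-primary part of $\Z[G]/(\sigma-c)=\Z/(c^d-1)$ is therefore the $G$-module $\mu_n$.
Dually, there is an exact sequence
\[
1\longrightarrow D\longrightarrow\mathbb T\longrightarrow\mathbb T\longrightarrow1,\qquad\mathbb T=\mathrm R_{L'/L}\mathbb G_{\mathrm m},
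\]
in which $D$ is finite with $p$-primary part $\Z/n$.
The boundary map $\mathbb T(L)\to\H^1(L,D)$ is surjective by Hilbert 90, and so is the norm $\mathbb T(L')\to\mathbb T(L)$.
Since boundary maps commute with corestriction, the assertion follows.

By \eqref{normlift} and \eqref{normvalues}, every $\chi\in\H^1(L,\Z/n)$ thus satisfies $(n/p)\chi=\chi_p(b)$ with $w(b)\in p\Gamma$.
Consequently the homomorphism
\[
{}_n\Br(L)\longrightarrow(\textstyle\bigwedge^2\Gamma)/p,\qquad\alpha\longmapsto\nu((n/p)\alpha),
\]
vanishes on all $\Z/n$-cyclic classes.

It does not vanish on $\alpha=\cor_{L'|L}\{\pi',T-\varpi\}_n$.
Indeed, put $L_2=LK_2$. The projection formula and the Steinberg relation for $\varpi/T$ give
\begin{align*}
(n/p)\alpha&=\cor_{L_2|L}\{\varpi,T-\varpi\}\\
&=\cor_{L_2|L}\{-\varpi/(T-\varpi),\,T\}=\{\phi(0)/\phi(T),\,T\}.
\end{align*}
Its invariant is $(1-p\rho)\wedge\frac1p=-(p\rho)\wedge\frac1p$, which generates $\bigwedge^2\Gamma$.

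Finally, $E'=E(\mu_n)$ is dense in $E'\otimes_EL$, which is a product of copies of $L'$.
Choose $a,b\in E'$ close to $\pi'$ and $T-\varpi$ in the given copy, and close to $1$ in the others.
Then $\cor_{E'|E}\{a,b\}_n$ restricts to $\alpha$, so it is not a sum of $\Z/n$-cyclic classes.
\end{proof}

If $K_1/K$ is finite and $X_K(K_1)$ is nonempty, then $X_K(K_1)$ is a $K_1$-analytic manifold of dimension one.
The points defined over proper subfields are nowhere dense in it.
So the points with residue field exactly $K_1$ are dense, a fact we use twice.

\begin{Lemma}\label{dense}
Suppose $X_K(K_1)$ is nonempty. Let $w$ be a real valuation on $K_1(T)$ that extends that of $K_1$ and has $w(T)>0$.
Then $F$ embeds densely in the completion $L$.
\end{Lemma}

\begin{proof}
Let $z$ be a closed point with residue field $K_1$. A local parameter $t\in F$ at $z$ gives an inclusion $F\subset K_1((t))$.
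Choose $u\in\O_{X_K,z}$ whose value $\xi$ generates $K_1/K$, and $u_1\in\O_{X_K,z}$ such that $F=K(t,u_1)$.
The expansions of $u$ and $u_1$ have positive radius of convergence.
For large $N$ the substitution $t=p^NT$ therefore maps $F$ into the fraction field of $\O_{K_1}[[T]]$, which embeds in $L$ by Weierstrass preparation.
For large $N$ the image of $u$ is so close to $\xi$ that the closure of $F$ contains $\xi$, by Krasner's lemma.
The closure also contains $T$, so it is $L$.
\end{proof}

For $p=2$ there is a second obstruction, which comes from Wang's counterexample to Grunwald's theorem \cite{Wa48}.

\begin{Proposition}\label{wang}
Let $p=2$ and $n=2^r$. Suppose $X_K$ has a point over a finite extension $K_0/K$ such that $K_0(\mu_n)/K_0$ is not cyclic.
Then ${}_n\Br(F)$ is not generated by $\Z/n$-cyclic classes.
\end{Proposition}

\begin{proof}
The Galois group is $\{\pm1\}\times(1+2^s\Z)\subset(\Z/n)^*$ for some $2\le s<r$.
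Put $\zeta=\zeta_{2^s}$ and $\eta=2+\zeta+\zeta^{-1}\in K_0$.
Then $K_0(\zeta)=K_0(\sqrt{-1})$, and $K_0(\zeta_{2^{s+1}})=K_0(\sqrt{-1},\sqrt\eta)$ is biquadratic.
The element
\[
a_0=\eta^{n/2}=(1+\zeta)^n
\]
is a square in $K_0$ and an $n$-th power in $K_0(\sqrt{-1})$.
Choose a quadratic extension $M/K_0$ not contained in the biquadratic field.
Neither $-1$ nor $\pm\eta$ is a square in $M$, so $a_0\notin M^{*n}$.

Let $Y=X_K\times_KK_0$. The group ${}_2\Br(Y)$ is finite, since $\H^2(Y,\mu_2)$ is.
Its elements are locally constant on $Y(M)$, and they vanish at the points of $Y(K_0)\subset Y(M)$ because $[M:K_0]=2$.
So there is a point $z\in Y(M)$ at which they all vanish, and whose image in $X_K$ has residue field $M$.
Using the residue map $\partial_z$, define
\[
I:{}_n\Br(F)\longrightarrow\Br(M),\qquad I(\alpha)=(a_0)\cdot\partial_z(\alpha).
\]
Up to sign, $I(\alpha)$ is the residue at $z$ of $(a_0)\cdot\alpha\in\H^3(FK_0,\mu_n^{\otimes2})$.

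Let $\chi\in\H^1(F,\Z/n)$, and put $\gamma=(a_0)\cdot\chi\in{}_2\Br(FK_0)$.
The residue of $\gamma$ at a closed point $y\in Y$ is $\pm(a_0)\cdot\partial_y\chi$, where $\partial_y\chi\in\H^0(\k(y),\Z/n(-1))$.
If $\sqrt{-1}\in\k(y)$, then $a_0$ is an $n$-th power in $\k(y)$.
Otherwise $2\,\partial_y\chi=0$, while $a_0$ is a square.
In both cases the residue vanishes, so $\gamma\in{}_2\Br(Y)$.
Hence $I((a)\cdot\chi)=\pm v_z(a)\gamma(z)=0$ for all $a\in F^*$.

On the other hand, local duality gives a $\theta\in\H^1(M,\Z/n)$ with $(a_0)\cdot\theta\ne0$.
Choose $u\in FM$ with a simple zero at the rational point of $X_K\times_KM$ defined by $z$, and with no zero or pole at the other points of the same fiber over $X_K$.
Then $\alpha=\cor_{FM|F}((u)\cdot\theta)$ has residue $\theta$ at $z$, so $I(\alpha)\ne0$.
\end{proof}

\begin{Theorem}\label{notgenerated}
Let $F$ be the function field of a smooth projective curve over a $p$-adic field, and let $p^r$ be the exact power of $p$ dividing $n$.
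Suppose the curve has a closed point whose residue field $K_0$ satisfies one of the following:
\begin{enumerate}[\rm a)]
\item $p^2$ divides the ramification index of $K_0(\mu_n)/K_0$;
\item $K_0(\mu_{p^r})/K_0$ is not cyclic.
\end{enumerate}
Then ${}_n\Br(F)$ is not generated by $\Z/n$-cyclic classes.
\end{Theorem}

\begin{proof}
The $p$-primary component of a $\Z/n$-cyclic class is $\Z/p^r$-cyclic, so we may assume $n=p^r$.
In case (b) we have $p=2$, and Proposition~\ref{wang} applies.
So assume that (a) holds and that $K_0(\mu_n)/K_0$ is cyclic.
Its maximal tamely ramified subextension $K_1$ satisfies the hypotheses of Proposition~\ref{wildfield}.
The result follows from Lemma~\ref{dense}.
\end{proof}

\begin{Corollary}
Let $F$ be the function field of a $p$-adic curve.
If $n$ is divisible by a sufficiently large power of $p$, then ${}_n\Br(F)$ is not generated by $\Z/n$-cyclic classes,
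although each of its elements has index dividing $n^2$.
For $F=\Q_p(t)$ it suffices that $p^3\mid n$.
\end{Corollary}

\begin{proof}
The ramification index of $\Q_p(\mu_{p^r})/\Q_p$ is $(p-1)p^{r-1}$.
So Theorem~\ref{notgenerated}(a) applies to any fixed closed point when $r$ is large, and to a $\Q_p$-point when $r\ge3$.
The bound on the index is \cite[Theorem 1]{PS14}.
\end{proof}

\begin{Remark}
For odd $p$ and $p^3\mid n$, generation also fails for $\Q(t)$.
This field is dense in $\Q_p(t)$ for the valuation used above, so Proposition~\ref{wildfield} applies to it.

Here is an explicit example over $\Q_2(t)$, with $n=8$.
Let $\theta$ be an unramified character of $\Q_2$ of order $16$.
The class $(t^2-5)\cdot\theta$ has period $8$, since $t^2-5$ is a norm from $\Q_2(\sqrt5)(t)$.
In the proof of Proposition~\ref{wang} we may take $a_0=16$, $M=\Q_2(\sqrt5)$, and $z$ the point $t=\sqrt5$.
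Then $I((t^2-5)\cdot\theta)$ has invariant $1/2$, so this class is not a sum of $\Z/8$-cyclic classes.
It is, however, $\Z/16$-cyclic.
Our results do not decide whether a Brauer group is always generated by cyclic algebras of unrestricted degree.
\end{Remark}

\end{document}
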